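# The Space Complexity of $k$-Means Clustering in Dynamic Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how much memory a one-pass algorithm needs to output $(1+\epsilon)$-approximate $k$-means centers when points of $\{1,\dots,\Delta\}^d$ are inserted and deleted. We show that $\tilde O(kd/\epsilon+k\sqrt d/\epsilon^2)$ bits suffice. We also show that $\tilde\Omega(kd/\epsilon+k\min\{k,\sqrt d\}/\epsilon^2)$ bits are necessary, even without deletions, when $k\ge3$ and $d$ is at least polylogarithmic. The bounds match unless $k<\sqrt d<1/\epsilon$. In high dimension, the algorithm uses polynomially less space than any coreset.

## 1 Introduction

In the $k$-means problem we are given a finite set $Q\subset\mathbb R^d$ and look for centers $C=(c_1,\dots,c_k)$ that minimize
$$\mathrm{cost}(Q,C)=\sum_{p\in Q}\min_j\|p-c_j\|^2 .$$
We write $\mathsf{OPT}$ for the minimum. In a *dynamic stream* [Ind04], $Q\subseteq[\Delta]^d$ is the outcome of a sequence of insertions and deletions, which the algorithm reads once.

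Hu, Song, Yang and Zhong [HSYZ18] gave the first $(1+\epsilon)$-approximation in this model with space nearly linear in $k$ and polynomial in $d$. Like most work on the problem, they maintain a *coreset*, a weighted set that preserves the cost of every solution. This approach has a limit: in high dimension, preserving all costs takes $\Omega(kd/\epsilon^2)$ bits [ZTHH24].

The purpose of a coreset, however, is to find one good solution. This paper studies the space needed for that task.

### 1.1 Our Results

Let $n$ bound the length of the stream. The symbols $\tilde O$ and $\tilde\Omega$ hide powers of $\log(nd\Delta/\epsilon)$.

**Theorem 1 (Upper bound).** *For every $\epsilon\in(0,1/2)$ there is a one-pass algorithm for dynamic streams that, with probability at least $2/3$, outputs $k$ centers of cost at most $(1+\epsilon)\mathsf{OPT}$. It uses*
$$\tilde O\Big(\frac{kd}{\epsilon}+\frac{k\sqrt d}{\epsilon^2}\Big)\ \text{bits.}$$

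**Theorem 2 (Lower bound).** *There is a constant $c$ with the following property. Let $k\ge3$, $\epsilon\in(0,1/2)$, $d\ge\log^c(kd/\epsilon)$ and $n,\Delta\ge(kd/\epsilon)^c$. Every one-pass algorithm with the guarantee of Theorem 1, even on insertion-only streams, uses*
$$\tilde\Omega\Big(\frac{kd}{\epsilon}+\frac{k\min\{k,\sqrt d\}}{\epsilon^2}\Big)\ \text{bits.}$$

In the range of Theorem 2, the space complexity is therefore $\tilde\Theta(kd/\epsilon+k\sqrt d/\epsilon^2)$ whenever $k\ge\sqrt d$ or $d\ge\epsilon^{-2}$. One of these conditions always holds if $k\ge1/\epsilon$. The following table compares Theorem 1 with earlier summaries.

| Summary | Bits |
|---|---|
| Coreset over a dynamic stream [HSYZ18] | $\tilde O(kd^{18}/\epsilon^6)$ |
| Optimal coreset, insertions only [CWZ23, WWXZ26] | $\tilde O(kd\min\{\sqrt k,\epsilon^{-2}\}/\epsilon^2)$ |
| Approximation-preserving coreset [PSS26] | $\tilde O(kd/\epsilon^3)$ |
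| Theorem 1, dynamic stream | $\tilde O(kd/\epsilon+k\sqrt d/\epsilon^2)$ |

Our results concern space. After the stream ends, the algorithm searches through $2^{\tilde O(k/\epsilon)}$ candidate solutions. Polynomial time is not to be expected, since the problem is APX-hard [ACKS15].

### 1.2 Our Techniques

**The algorithm.** We store $\tilde O(k/\epsilon)$ sampled points exactly. Combinations of these points include a near-optimal solution, but the sample is too small to identify it. To compare candidates, we store further samples at accuracies $\sigma=1/4,1/16,\dots$, down to about $\epsilon$. A sample of accuracy $\sigma$ is projected to $\tilde O(\min\{d,\sigma^{-2}\})$ dimensions. The cost of a candidate is then a telescoping sum over $\sigma$.

At accuracy $\sigma$, we describe a candidate by $\tilde O(k/\sigma)$ bits, where a Euclidean net would use $k/\sigma^2$. The terms of the telescoping sum have relative size $\sigma$, so about $(k/\sigma)(\sigma/\epsilon)^2$ samples suffice. They occupy
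$$\frac{k\sigma}{\epsilon^2}\cdot\min\{d,\sigma^{-2}\}\le\frac{k\sqrt d}{\epsilon^2}$$
words.

We can prove the required variance bound only for a candidate close to the optimum, and the algorithm does not test it. We avoid the need for a test by making the successive approximations *decreasing upper bounds*. Every term to be subtracted is then nonnegative, and a nonnegative mean has a lower confidence bound whatever its variance. So no candidate is undervalued, and the good one is valued accurately.

**The lower bound.** We build an instance in which a single center makes $D$ independent binary decisions, with $D$ as large as about $\sqrt d$. Each decision depends on the sign of an average of about $(\epsilon D)^{-2}$ input bits. The end of the stream determines which of $D^2$ coordinates is averaged, and over which points. The algorithm must therefore remember about $\epsilon^{-2}$ bits for each of $\Omega(kD)$ decisions.

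### 1.3 Related Work

Dynamic coresets based on grids were developed in [FS05, BFLSY17, HSYZ18]. Section 4 adapts their heavy cells, their count of cells near optimal centers, and the storing procedure of [HSYZ18]. Sampling a cell and then a point is also used in [CFJKVY22].

The optimal coreset size is $\tilde\Theta(k\epsilon^{-2}\min\{\sqrt k,\epsilon^{-2}\})$; see [HLW24, HHLX26] and the references there. Smaller summaries that preserve only good solutions appear in [FMS07, PSS26]. Like ours, they use the fact that $O(1/\epsilon)$ samples approximate a mean [IKI94].

Dexter, Drineas, Woodruff and Yasuda [DDWY23] study $k$-means under entrywise updates to an $n\times d$ matrix. They obtain the bounds $\tilde O(n/\epsilon^2+kd/\epsilon)$ and $\tilde\Omega(n/\epsilon+kd/\epsilon)$, so the term $kd/\epsilon$ already appears in their model. We include a short proof of that term for point streams. The new part of Theorem 2 is the second term.

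Several of our tools come from other areas.

- Telescoping over accuracies is the multilevel Monte Carlo method [Gil08], recently applied to norm estimation in [WXZ26].
- Our logarithmic estimator is a one-sided version of Catoni's [Cat12].
- Lemma 8 is a randomized analogue of multiplying two entropy bounds of Maurey type [Car85].
- Packing $\epsilon^{-2}$ bits into a cube of dimension $O(\log(1/\epsilon))$ by Fourier analysis follows [LWW20].

## 2 Preliminaries

**Notation.** Let $L=\lceil C_0\log(nd\Delta/\epsilon)\rceil$ for a large constant $C_0$, and assume $k\le n$. "With high probability" (w.h.p.) means with failure probability $2^{-\Omega(L)}$. We take union bounds over polynomially many such events without comment. We write $x_+=\max\{x,0\}$. The internal accuracy is $\gamma=\epsilon/L^{c_0}$ for a large constant $c_0$.

**The dynamic streaming model.** We follow [HSYZ18]. Only points that are present may be deleted, and the final input $Q$ is a set. Space is the number of bits kept during the stream, including random seeds.

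**Geometric tools.**

**Lemma 3 (Johnson–Lindenstrauss with a short seed [CW09]).** *For $\sigma\in(0,1]$ there is a random $t\times d$ matrix $G$ with $t=O(L/\sigma^2)$, entries $\pm t^{-1/2}$ and a seed of $O(L\log(td))$ bits, such that for fixed $x,y$, w.h.p.,*
$$|\langle Gx,Gy\rangle-\langle x,y\rangle|\le\sigma\|x\|\|y\|.$$

**Lemma 4 (Maurey).** *A convex combination of vectors of norm at most $R$ is within $R/\sqrt t$ of an average of $t$ of them, with repetitions allowed.*

Indeed, the average of $t$ independent draws has mean squared error at most $R^2/t$.

**Streaming tools.**

**Lemma 5.** *The following are known.*

1. *[Gan05] For a dynamic stream of $b$-bit items, $\tilde O(sb)$ bits suffice w.h.p. to list the surviving items if there are at most $s$, and to report failure otherwise.*
2. *[CCF02] For a frequency vector $f$ on a universe of size $2^{\tilde O(1)}$, $\tilde O(s)$ bits suffice w.h.p. to estimate all entries within $\|f'\|_2/\sqrt s$. Here $f'$ is $f$ without its $s$ largest entries.*
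3. *[BR94] A sum of $4L$-wise independent $[0,1]$-valued variables with total mean $\mu$ is $O(\mu+L)$ w.h.p.*
4. *[HSYZ18] In dimension $O(L)$, with $O(L)$-bit coordinates, $\tilde O(k)$ bits suffice to compute a $1/4$-coreset of a dynamic stream with probability $0.9$. This gives a constant-factor estimate of the optimal cost.*

## 3 An Offline Selection Procedure

This section shows how to find good centers from limited information about $Q$. Section 4 collects that information from a stream. We assume $|Q|>k$. Proofs of the lemmas are in Appendix A.

### 3.1 Skeletons and Probes

**Definition 6 (Skeleton).** A skeleton of scale $\Lambda$ is a family of $\tilde O(k)$ subsets of $Q$, called *cells*, with each point in $O(L)$ cells. Each cell $K$ has a radius $r_K\ge\mathrm{diam}(K)$, an *anchor* $a_K\in K$ and a number $\hat n_K$. Each point $p$ has an *owner* $K(p)\ni p$.

Write $a_p=a_{K(p)}$, $r_p=r_{K(p)}$ and $u_p=p-a_p$. Let $n_K$ be the number of points owned by $K$. We require:

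- **(S1)** $\mathsf{OPT}\le\Lambda=\tilde O(\mathsf{OPT})$ and $\sum_p r_p^2\le\Lambda$.
- **(S2)** $|K|r_K^2=\tilde\Omega(\Lambda/k)$ for every cell.
- **(S3)** $n_K\le\hat n_K\le n_K+\gamma\tau_K$, for numbers $\tau_K\le16|K|$ with $\sum_K\tau_Kr_K^2\le\Lambda$.

**Definition 7 (Probe).** A probe is a random vector $w\in\mathbb R_{\ge0}^Q$ such that $\mathbf E w_p=1$ for all $p$ and
$$\mathbf{Var}\Big(\sum_pw_pg_p\Big)\le\Lambda\sum_p\frac{g_p^2}{r_p^2}\qquad\text{for all }g\in\mathbb R^Q.\tag{1}$$
To *read* a probe through a linear map $\Pi$ is to learn $(w_p,K(p),\Pi p)$ for every $p$ with $w_p\neq0$. All probes below are independent and identically distributed.

Let $\sigma_\ell=4^{-\ell}$, and let $m$ be the least integer with $\sigma_m\le\gamma$. Put $\Pi_0=0$. For $1\le\ell\le m$, let $\Pi_\ell$ be the matrix of Lemma 3 with accuracy $\sigma_\ell$, or the identity if that has fewer rows. We condition on the high-probability event that
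$$|\langle\Pi_\ell x,\Pi_\ell y\rangle-\langle x,y\rangle|\le\sigma_\ell\|x\|\|y\|\quad\text{for all }x,y\in Q-Q\text{ and }0\le\ell\le m.\tag{2}$$

### 3.2 Candidates and Their Scores

Read $\lceil k/\gamma\rceil$ probes through the identity. Let $A\subseteq Q$ consist of the points seen and all anchors, and set
$$\mathcal D=\{0\}\cup\{(x-y)/\|x-y\|:x,y\in A,\ x\ne y\}.$$
A *candidate* specifies, for each $j\in[k]$:

- an anchor $b_j$;
- a length $R_j\in\{2^t\sqrt{\Lambda/n}:t=0,\dots,L\}$;
- an average $v_j$ of $\lceil1/\gamma\rceil$ elements of $\mathcal D$;
- a positive integer $\kappa_j$, subject to $\sum_j\kappa_j\le2k$.

Its centers are $c_j=b_j+R_jv_j$. The integer $\kappa_j$ controls how precisely $c_j$ will be described. Put $\rho_j=R_j/\kappa_j$ and $h_{pj}=\|a_p-b_j\|$. Define the *shifted cost* and the *slack* by
$$\phi(p,j)=\|p-c_j\|^2-\|u_p\|^2,\qquad e(p,j)=r_p(h_{pj}+R_j)+\rho_jh_{pj}.$$
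The total shift $\Gamma=\sum_p\|u_p\|^2$ is the same for all candidates.

The next lemma achieves accuracy $1/t$ with about $t$ bits.

**Lemma 8 (Rounding).** *Let $\mathcal V$ be a set of $2^{O(L)}$ vectors of norm at most $2$ and dimension at most $2d$, and let $t\le2^{O(L)}$ be a positive integer. Given a random seed $\omega$ of $\tilde O(1)$ bits, every $V\in\mathrm{conv}\,\mathcal V$ has a code of $\tilde O(t)$ bits. The code and the seed determine a vector $\hat V$ such that, for fixed $V$ and $z$, w.h.p. $|\langle z,\hat V-V\rangle|\le\|z\|/t$.*

Apply the lemma with $\mathcal V=\{(x,\Pi_\ell x):x\in\mathcal D\}$, $V=(v_j,\Pi_\ell v_j)$ and $t=\kappa_j/\sigma_\ell$, and call the result $\hat V_{\ell j}$. The same seed is used for all $\ell$ and $j$.

Let $\nu_j$ be $\|v_j\|^2$ rounded so that $R_j\,\big|\nu_j-\|v_j\|^2\big|\le\sigma_m\min_Kr_K$. By (S2), this takes $O(L)$ bits. With $z_{\ell pj}=(a_p-b_j,\Pi_\ell u_p)$, define
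$$\phi_\ell(p,j)=h_{pj}^2+2\langle\Pi_\ell u_p,\Pi_\ell(a_p-b_j)\rangle-2R_j\langle z_{\ell pj},\hat V_{\ell j}\rangle+R_j^2\nu_j,$$
$$\Phi_\ell(p)=\min_j\big(\phi_\ell(p,j)+14\sigma_\ell\,e(p,j)\big),\qquad\delta_\ell(p)=\big(\Phi_{\ell-1}(p)-\Phi_\ell(p)\big)_+ .$$

We extend these definitions to a cell $K$ by treating it as the point $a_K$, with anchor $a_K$ and radius $r_K$. Since $\Pi_0=0$, we have $\Phi_0(p)=\Phi_0(K(p))$. The value $\delta_\ell(p)$ can be computed from $K(p)$, $\Pi_{\ell-1}p$ and $\Pi_\ell p$.

Call a seed *good* for a candidate if the estimate of Lemma 8 holds for $z_{\ell pj}$ and $\hat V_{\ell j}$, for all $\ell$, all $j$, and all points and cells $p$. For each candidate, at least $9/10$ of the seeds are good.

**Lemma 9 (Nested bounds).** *For a good seed, and for every point or cell $p$,*
$$\Phi_0(p)\ge\Phi_1(p)\ge\dots\ge\Phi_m(p)\ge\min_j\phi(p,j).$$
*Moreover, $\Phi_\ell(p)\le\phi(p,j)+21\sigma_\ell e(p,j)$ for all $\ell$ and $j$.*

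Fix the skeleton, the set $A$ and the maps $\Pi_\ell$. The function $\delta_\ell$ is then determined by the seed, the values $b_j,R_j,\kappa_j,\nu_j$, and the codes at levels $\ell-1$ and $\ell$. Since $\sum_j\kappa_j\le2k$, we can fix in advance a number $H_\ell=\tilde O(k/\sigma_\ell)$ such that at most $2^{H_\ell-L}$ functions $\delta_\ell$ occur over all candidates and seeds. Set
$$N_\ell=\lceil H_\ell\sigma_\ell^2/\gamma^2\rceil=\tilde O(k\sigma_\ell/\gamma^2),\qquad\theta_\ell=\gamma/(\sigma_\ell^2\Lambda).$$

> **Algorithm 1: Selecting the centers**
>
> **Input:** $\Lambda$, the triples $(a_K,r_K,\hat n_K)$, and access to probes.
>
> 1. Read $\lceil k/\gamma\rceil$ probes through the identity and form the candidates.
> 2. For $\ell=1,\dots,m$, read new probes $w^{\ell,1},\dots,w^{\ell,N_\ell}$ through $(\Pi_{\ell-1},\Pi_\ell)$.
> 3. For every candidate and every seed, compute
> $$M_\ell=\frac1{N_\ell\theta_\ell}\sum_{i=1}^{N_\ell}\ln\Big(1+\theta_\ell\sum_pw^{\ell,i}_p\delta_\ell(p)\Big),\qquad U=\sum_K\hat n_K\Phi_0(K)-\sum_{\ell=1}^mM_\ell .$$
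> 4. The *score* of a candidate is the median of $U$ over all seeds. Output the centers of a candidate with the least score.

**Theorem 10.** *With probability at least $0.95$, Algorithm 1 outputs centers of cost at most $(1+\epsilon)\mathsf{OPT}$.*

### 3.3 Analysis

The first lemma says that no candidate is undervalued. It needs no variance bound.

**Lemma 11.** *W.h.p., every candidate $C$ has score at least $\mathrm{cost}(Q,C)-\Gamma-m\gamma\Lambda$.*

Fix an optimal solution with clusters $S_j$, sizes $W_j\ge1$ and centroids $c_j^*$. Let $j(p)$ be the index of the cluster of $p$, and let $D_p=\|p-c^*_{j(p)}\|$.

**Lemma 12.** *With probability at least $0.98$ over Step 1, there is a candidate $C^\circ$ in which each $b_j$ is an anchor nearest to $c_j^*$, and*
$$\sum_jW_j\|c_j-c_j^*\|^2=O(\gamma\Lambda),\qquad\sum_jW_jR_j^2=O(\Lambda),\qquad\rho_j^2=O\Big(\frac{\Lambda}{kW_j}\Big).$$

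The next lemma controls the variance for this candidate. Its proof uses the optimality of the $c_j^*$ through a swap argument.

**Lemma 13.** *For $C^\circ$, the slacks $e_p=e(p,j(p))$ satisfy $\sum_pe_p=O(\Lambda)$ and $\sum_pe_p^2/r_p^2=\tilde O(\Lambda)$.*

**Lemma 14.** *With probability at least $0.99$ over Step 2, the score of $C^\circ$ is at most $\mathsf{OPT}-\Gamma+\tilde O(\gamma\Lambda)$.*

*Proof of Theorem 10.* The score of the output is at most that of $C^\circ$. By Lemmas 11, 12 and 14, its cost is at most $\mathsf{OPT}+\tilde O(\gamma\Lambda)$. By (S1), the error is at most $\gamma L^{O(1)}\mathsf{OPT}$, with an exponent that does not depend on $c_0$. Taking $c_0$ large completes the proof. ∎

## 4 Selecting Centers over a Dynamic Stream

We now obtain a skeleton and probes from the stream. The two lemmas of this section are proved in Appendix B.

**A coarse projection.** By Lemma 3 there is a map $\psi:\mathbb R^d\to\mathbb R^{d_0}$ with $d_0=\Theta(L)$ such that, w.h.p., $\|x\|\le\|\psi x\|\le2\|x\|$ for all $x\in Q-Q$. The map is a multiple of a sign matrix, so $\psi p$ identifies a point $p\in Q$ with $O(L^2)$ bits.

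The cost of a cluster $S$ about its centroid is $\frac1{2|S|}\sum_{p,q\in S}\|p-q\|^2$. Hence the optimal cost of $\psi Q$ lies in $[\mathsf{OPT},4\mathsf{OPT}]$.

**Grids and heavy cells.** Suppose we are given a guess $o$ with $\mathsf{OPT}\le o=O(\mathsf{OPT})$. Impose nested grids on $\mathbb R^{d_0}$ with a common random shift. Level $i\ge0$ has side length $g_i=2^{-i}\sqrt{o/k}$ and threshold $T_i=4^i$. The last level is the first one with $T_i>4n$. We identify a grid cell with the set of points of $Q$ that $\psi$ maps into it.

We estimate the size of every level-$i$ cell within $\gamma T_i$. A cell is *heavy* if its estimate is at least $T_i/2$ and, when $i>0$, its parent is heavy. The skeleton consists of the heavy cells, with $r_K=\sqrt{d_0}\,g_i$ at level $i$. A point is owned by the deepest heavy cell that contains it. We take $\Lambda=C_1L^4o$ for a large constant $C_1$.

**Lemma 15.** *Using $\tilde O(k/\gamma^2)$ bits, with probability at least $0.98$, we can identify the heavy cells and compute numbers $\hat n_K$ that satisfy Definition 6, apart from the choice of anchors. On the same event, at every level $i$,*
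$$\sum_{K\text{ at level }i}\min\{1,|K|/T_i\}=O(kL^2).\tag{3}$$

**Probes.** At each level $i\ge1$, select each grid cell with probability $1/k$ and each point with probability $1/T_i$. Use independent $4L$-wise independent hash functions, and hash a point by $\psi p$. (In these rates and the weights below, $k$ may be rounded up to a power of two.)

If $p$ is owned at level $i-1$, put $w_p=kT_i$ when both $p$ and its level-$i$ cell are selected at level $i$. Otherwise put $w_p=0$.

**Lemma 16.** *On the event of Lemma 15, $w$ is a probe. W.h.p., it can be read through any of our maps with $t$ rows using $\tilde O(t)$ bits. Reading $\tilde O(k)$ probes through the identity reveals a point of every heavy cell w.h.p.*

**The final algorithm.**

> **Algorithm 2: $k$-means over a dynamic stream**
>
> Run Steps 1–3 in parallel during the pass, with independent randomness apart from $\psi$.
>
> 1. Run Lemma 5(1) with $s=k$. If it recovers $Q$, output $Q$.
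> 2. Run Lemma 5(4) on the projected stream.
> 3. For each power of two $o$ between $1/2$ and $O(nd\Delta^2)$, maintain the structure of Lemma 15, $\tilde O(k)$ probes for the anchors, and the probes required by Algorithm 1.
> 4. Use Step 2 to choose $o$ with $\mathsf{OPT}\le o=O(\mathsf{OPT})$. Run Algorithm 1 for this guess.

*Proof of Theorem 1.* If $|Q|\le k$, Step 1 succeeds w.h.p. Otherwise two grid points share a cluster, so $\mathsf{OPT}\ge1/2$ and a suitable guess exists. Lemmas 5, 15 and 16 and Theorem 10 give success probability at least $0.8$.

There are $O(L)$ guesses, and every structure has a size fixed in advance. The total number of bits is
$$\tilde O\Big(\frac{k}{\gamma^2}+\frac{kd}{\gamma}+\sum_{\ell=1}^m\frac{k\sigma_\ell}{\gamma^2}\min\{d,\sigma_\ell^{-2}\}\Big)=\tilde O\Big(\frac{kd}\epsilon+\frac{k\sqrt d}{\epsilon^2}\Big),$$
because $\min\{\sigma d,1/\sigma\}\le\sqrt d$. ∎

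## 5 Lower Bounds

Notation is local to this section and to Appendix C, which contains the missing proofs. Here $L=\lceil C_0\log(kd/\epsilon)\rceil$, and we may assume $d\ge4L^2$. Alice runs the algorithm on the first part of a stream and sends its memory to Bob, who supplies the rest. Random bits are public.

### 5.1 Pinned Instances

We use weighted real instances. Their weights have a common denominator, and this denominator, the total weight and all coordinates are bounded by $\mathrm{poly}(kd/\epsilon)$.

An instance has three kinds of points. Bob holds *hubs*, whose weight is a sufficiently large polynomial, and *sites* of weight $W$. Alice holds *light points* $p$ of weights $w_p$. The instance is *pinned* if:

- there are $k$ hubs and sites in total, at pairwise distances at least $1$;
- every point is within distance $3$ of a hub;
- for every $c\in\mathbb R^d$,
$$\mathrm{gain}(c):=\sum_{p\text{ light}}w_p\big(\mathrm{dist}^2(p,\text{hubs})-\|p-c\|^2\big)_+\le W/100 .$$

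**Lemma 17.** *Suppose an algorithm as in Theorem 2 uses $S$ bits. On a pinned instance, an $S$-bit message lets Bob find, with probability $2/3$, a solution of cost at most $(1+\epsilon)\mathsf{OPT}+\epsilon$ that consists of the hubs and one center within $1/10$ of each site.*

**Lemma 18.** *Let $z$ be uniform in $\{\pm1\}^T$ and let $\mathcal O$ be an orthogonal matrix. If an $S$-bit message about $z$ lets Bob compute $\zeta\in\{\pm1\}^T$ with $\mathbf E\langle\zeta,\mathcal Oz\rangle\ge T/5$, then $S=\Omega(T)$.*

Our instances consist of components placed $100$ apart along an extra coordinate. We add isolated hubs to bring the number of hubs and sites to $k$. Each component is described relative to its own origin.

### 5.2 Many Decisions per Center

Let $D$ be an integer with $1\le D\le\min\{k/3,\sqrt d/3,1/(\epsilon L^{16})\}$. Let $N=2^s$ be the largest power of two with $\sqrt N\le1/(\epsilon DL^{16})$, so that $s+1\le L$. Put
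$$W=DL^4,\qquad\sigma=1/(DL^7),\qquad B=L^2/\sqrt N .$$

There are $\lfloor k/(3D)\rfloor$ components. They use orthonormal vectors $f_1,\dots,f_D,g_1,\dots,g_D$ and a space $E=\mathbb R^{D^2}\oplus\mathbb R^{(s+1)^2}\oplus\mathbb R$ orthogonal to these vectors. A *switch* $e$ is a component together with a pair $(i,j)\in[D]^2$. There are $M=\Omega(kD)$ switches.

**Alice's points.** For each switch $e$ and each $y\in\{0,1\}^s$, Alice holds a uniformly random vector $z_{ey}\in\{\pm1\}^{D^2}$. With $\bar y=(y,1)$, let
$$u_{ey}=\Big(\sigma z_{ey},\ \frac{20L^2}W\,\bar y\otimes\bar y,\ 0\Big)\in E.$$
Then $\|u_{ey}\|\le21/L$. On each *side* $\pm$ of the switch, she inserts the points $f_i\pm\sqrt2g_j+u_{ey}$, each of weight $1/N$. On each side she also inserts a *ballast* point $f_i\pm\sqrt2g_j$ of weight $1$.

**Bob's points.** A *query* consists of $\beta\in[D^2]$, $x\in\{0,1\}^s$, $t\in\{0,\dots,s\}$ and $b\in[-B,B]$. Let
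$$I=\{y:\langle x,y\rangle=t\},\qquad\theta=1+|I|/N,\qquad\bar x=(x,-t).$$
In each component, Bob inserts the $D$ sites $f_i$ and the $2D$ hubs $\pm\sqrt2g_j+h_\pm$, where
$$h_\pm=\Big(\mp\tfrac12\mathbf 1_\beta,\ \frac{\bar x\otimes\bar x}{2L^2},\ \eta_\pm\Big)\in E.$$
Here $\mathbf 1_\beta$ is a standard basis vector, and $\eta_\pm$ is chosen so that $\|h_\pm\|^2=1\pm\sigma b/\theta$.

A light point $p$ on side $\pm$ of the switch $(i,j)$ has its own site $f_i$ and its own hub $\pm\sqrt2g_j+h_\pm$. Let $u_p$ be its $E$-component. Let $\xi_p$ be its squared distance to its hub minus its squared distance to its site. Then $\xi_p=\|h_\pm\|^2-1-2\langle u_p,h_\pm\rangle$. For ballast this equals $\pm\sigma b/\theta$, and for the other points
$$\xi_p=\pm\sigma\Big(\frac b\theta+z_{ey}(\beta)\Big)-\frac{20}W\big(\langle x,y\rangle-t\big)^2.\tag{4}$$

Compared with serving each light point from its own hub, a center at $f_i+\delta$ saves
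$$G(\delta)=\sum_pw_p\big(\xi_p+2\langle p-f_i,\delta\rangle-\|\delta\|^2\big)_+-W\|\delta\|^2,$$
where the sum is over the light points of that site. Define
$$Y_e=\frac1N\sum_{y\in I}z_{ey}(\beta).$$
The key fact is that the $D$ decisions of a center decouple exactly.

**Lemma 19.** *The instance is pinned. Suppose that $|\langle z_{ey},z_{e'y'}\rangle|\le DL$ whenever $(e,y)\ne(e',y')$. Then for each site $f_i$ there is a number $G_0$ such that, for every $\chi\in\{\pm1\}^D$,*
$$\max\{G(\delta):\chi_j\langle\delta,g_j\rangle\ge0\text{ for all }j\}=G_0+\sigma\sum_j\chi_j\,(Y_{(i,j)}+b).$$

A good solution thus reveals the sign of $Y_e+b$ for most switches. By varying the query, Bob learns the Hadamard transform of Alice's bits.

**Proposition 20.** *For $D$ as above, the algorithm uses $\tilde\Omega(kD/\epsilon^2)$ bits.*

### 5.3 Completing the Proof

**Proposition 21.** *For every integer $m$ with $1\le m\le\min\{d/4,1/(\epsilon L^2)\}$, the algorithm uses $\Omega(kdm)$ bits.*

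*Proof of Theorem 2.* If $\epsilon>L^{-16}$, the claimed bound is at most $kd$ up to powers of $L$. It holds because an input of $k$ points must be output exactly, and there are $2^{\Omega(kd)}$ such inputs.

Otherwise Propositions 20 and 21 give the bounds
$$\tilde\Omega\big(k\min\{k,\sqrt d,1/\epsilon\}/\epsilon^2\big)\qquad\text{and}\qquad\tilde\Omega\big(kd\min\{d,1/\epsilon\}\big).$$
The term $kd/\epsilon$ follows from the second bound if $d\ge1/\epsilon$, and from the first if $d<1/\epsilon$. The term $k\min\{k,\sqrt d\}/\epsilon^2$ follows from the first bound if $\sqrt d\le1/\epsilon$, and is at most $kd/\epsilon$ otherwise. ∎

## 6 Conclusion

When $k\ge\sqrt d$ or $d\ge\epsilon^{-2}$, solving $k$-means in one pass takes $\tilde\Theta(d/\epsilon+\sqrt d/\epsilon^2)$ bits per center, and deletions cost only logarithmic factors. In the range $k<\sqrt d<1/\epsilon$, our bounds leave a gap of at most $\tilde O(\sqrt d/k)$. We have not optimized the logarithmic factors.

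## References

- [ACKS15] P. Awasthi, M. Charikar, R. Krishnaswamy, A. K. Sinop. The hardness of approximation of Euclidean k-means. SoCG 2015.
- [BFLSY17] V. Braverman, G. Frahling, H. Lang, C. Sohler, L. F. Yang. Clustering high dimensional dynamic data streams. ICML 2017.
- [BR94] M. Bellare, J. Rompel. Randomness-efficient oblivious sampling. FOCS 1994.
- [Car85] B. Carl. Inequalities of Bernstein–Jackson-type and the degree of compactness of operators in Banach spaces. Ann. Inst. Fourier, 1985.
- [Cat12] O. Catoni. Challenging the empirical mean and empirical variance: a deviation study. Ann. Inst. H. Poincaré, 2012.
- [CCF02] M. Charikar, K. Chen, M. Farach-Colton. Finding frequent items in data streams. ICALP 2002.
- [CFJKVY22] A. Czumaj, A. Filtser, S. H.-C. Jiang, R. Krauthgamer, P. Veselý, M. Yang. Streaming facility location in high dimension via geometric hashing. arXiv:2204.02095.
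- [CW09] K. Clarkson, D. Woodruff. Numerical linear algebra in the streaming model. STOC 2009.
- [CWZ23] V. Cohen-Addad, D. Woodruff, S. Zhou. Streaming Euclidean k-median and k-means with o(log n) space. FOCS 2023.
- [DDWY23] G. Dexter, P. Drineas, D. Woodruff, T. Yasuda. Sketching algorithms for sparse dictionary learning: PTAS and turnstile streaming. arXiv:2310.19068.
- [FMS07] D. Feldman, M. Monemizadeh, C. Sohler. A PTAS for k-means clustering based on weak coresets. SoCG 2007.
- [FS05] G. Frahling, C. Sohler. Coresets in dynamic geometric data streams. STOC 2005.
- [Gan05] S. Ganguly. Counting distinct items over update streams. ISAAC 2005.
- [Gil08] M. Giles. Multilevel Monte Carlo path simulation. Operations Research, 2008.
- [HHLX26] J. Hu, L. Huang, J. Li, B. Xu. Tight coreset bounds for (k,z)-clustering in Euclidean and doubling metrics. arXiv:2610.34373.
- [HLW24] L. Huang, J. Li, X. Wu. On optimal coreset construction for Euclidean (k,z)-clustering. STOC 2024.
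- [HSYZ18] W. Hu, Z. Song, L. F. Yang, P. Zhong. Nearly optimal dynamic k-means clustering for high-dimensional data. arXiv:1802.00459.
- [IKI94] M. Inaba, N. Katoh, H. Imai. Applications of weighted Voronoi diagrams and randomization to variance-based k-clustering. SoCG 1994.
- [Ind04] P. Indyk. Algorithms for dynamic geometric problems over data streams. STOC 2004.
- [LWW20] Y. Li, R. Wang, D. Woodruff. Tight bounds for the subspace sketch problem with applications. SODA 2020.
- [PSS26] M. Prabhu, C. Schwiegelshohn, S. Shyam. Approximation preserving coresets. arXiv:2606.17316.
- [Ver18] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
- [WWXZ26] L. Wang, D. Woodruff, S. Xie, S. Zhou. Space-optimal streaming algorithms via efficient encodings. arXiv:2611.40650.
- [WXZ26] D. Woodruff, S. Xie, S. Zhou. Tight bounds for distributed norm estimation. arXiv:2612.02270.
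- [ZTHH24] X. Zhu, Y. Tian, L. Huang, Z. Huang. Space complexity of Euclidean clustering. arXiv:2403.02971.

## A Missing Details in Section 3

**Proof of Lemma 8.** By Lemma 4, some average $y$ of $t$ elements of $\mathcal V$ has $\|V-y\|\le2/\sqrt t$. Choose $y$ independently of the seed. Let $G$ be the matrix of Lemma 3 with accuracy $1/(4\sqrt t)$, which has $O(Lt)$ rows.

The code consists of the $t$ elements and a rounding $q$ of $G(V-y)$. With $O(L)$ bits per entry, we can ensure $\|G^\top(q-G(V-y))\|\le1/(2t)$. Put $\hat V=y+G^\top q$. W.h.p., $\langle Gz,G(V-y)\rangle$ is within $\|z\|/(2t)$ of $\langle z,V-y\rangle$. Adding the two errors proves the lemma. ∎

**Proof of Lemma 9.** We drop the indices $p$ and $j$. Since $p-c=(a-b)+u-Rv$,
$$\phi=h^2+2\langle u,a-b\rangle-2R\big(\langle a-b,v\rangle+\langle u,v\rangle\big)+R^2\|v\|^2 .$$
Passing from $\phi$ to $\phi_\ell$ introduces four errors.

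- Projecting $\langle u,a-b\rangle$ costs at most $2\sigma_\ell rh$, by (2).
- Projecting $\langle u,v\rangle$ costs at most $2\sigma_\ell rR$, by (2) and because $v\in\mathrm{conv}\,\mathcal D$.
- Using $\hat V$ costs at most $2R\|z\|\sigma_\ell/\kappa\le2\sigma_\ell\rho(h+2r)$.
- Using $\nu$ costs at most $\sigma_\ell rR$.

As $\rho\le R$, the total is at most $7\sigma_\ell e$. Therefore
$$\phi_\ell+14\sigma_\ell e\in[\phi+7\sigma_\ell e,\ \phi+21\sigma_\ell e].$$
Since $21\sigma_\ell\le7\sigma_{\ell-1}$, these values are nonincreasing in $\ell$. Taking the minimum over $j$ gives the lemma. ∎

**Proof of Lemma 11.** Fix $\ell$ and one of the possible functions $\delta_\ell$. Let $\mu_\ell=\sum_p\delta_\ell(p)$. The probes of Step 2 are independent and unbiased, so
$$\mathbf E\,e^{N_\ell\theta_\ell M_\ell}=(1+\theta_\ell\mu_\ell)^{N_\ell}\le e^{N_\ell\theta_\ell\mu_\ell}.$$
We have $N_\ell\theta_\ell\gamma\Lambda\ge H_\ell$. Markov's inequality gives $\Pr[M_\ell>\mu_\ell+\gamma\Lambda]\le e^{-H_\ell}$. By a union bound, w.h.p. $M_\ell\le\mu_\ell+\gamma\Lambda$ for all levels, candidates and seeds.

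For a good seed, Lemma 9 gives $\sum_\ell\mu_\ell=\sum_p(\Phi_0(p)-\Phi_m(p))$. Hence
$$U=\sum_p\Phi_m(p)+\sum_K(\hat n_K-n_K)\Phi_0(K)+\sum_\ell(\mu_\ell-M_\ell).\tag{5}$$
The first sum is at least $\mathrm{cost}(Q,C)-\Gamma$. The second is nonnegative, because $\Phi_0(K)\ge\min_j\|a_K-c_j\|^2$. The third is at least $-m\gamma\Lambda$. Most seeds are good, so the median obeys the same bound. ∎

**Proof of Lemma 12.** Let $b_j$ be an anchor nearest to $c_j^*$. For every cell $K$ and every $q\in K$,
$$\|a_K-b_{j(q)}\|\le2\|a_K-c^*_{j(q)}\|\le2(r_K+D_q).\tag{6}$$
In particular, $h_p:=h_{p,j(p)}$ satisfies $\sum_ph_p^2=O(\Lambda)$.

Let $\bar w$ be the average of the probes of Step 1, and define
$$\hat c_j=\frac1{W_j}\sum_{p\in S_j}(a_p+\bar w_pu_p),\qquad R_j'=\frac1{W_j}\sum_{p\in S_j}(h_p+\bar w_pr_p).$$
Every $p$ with $\bar w_p\ne0$ lies in $A$. Hence $\hat c_j-b_j\in R'_j\,\mathrm{conv}\,\mathcal D$.

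We have $\mathbf E\hat c_j=c_j^*$. Applying (1) to each coordinate of $\hat c_j$, and to $R_j'$, gives
$$\mathbf E\,W_j\|\hat c_j-c_j^*\|^2\le\frac{\gamma\Lambda}k,\qquad\mathbf E\,W_jR_j'^2\le\sum_{p\in S_j}(h_p+r_p)^2+\frac{\gamma\Lambda}k .$$
By Markov's inequality, with probability $0.98$ both $\sum_jW_j\|\hat c_j-c_j^*\|^2=O(\gamma\Lambda)$ and $\sum_jW_jR_j'^2=O(\Lambda)$.

Let $R_j$ be the least permitted length that is at least $R_j'$. Then $R_j^2\le4R_j'^2+\Lambda/n$, so $\sum_jW_jR_j^2=O(\Lambda)$. Lemma 4 gives $v_j$ with $\|c_j-\hat c_j\|^2\le\gamma R_j^2$. This proves the first two bounds.

Finally, let $Z=\sum_jR_j\sqrt{W_j}$, which is $O(\sqrt{k\Lambda})$ by Cauchy–Schwarz. Take $\kappa_j=\lceil kR_j\sqrt{W_j}/Z\rceil$. Then $\sum_j\kappa_j\le2k$ and $\rho_j\le Z/(k\sqrt{W_j})$. ∎

**Proof of Lemma 13.** Write $j=j(p)$. We have
$$e_p=O(r_p^2+h_p^2+R_j^2),\qquad e_p^2/r_p^2=O(h_p^2+R_j^2+\rho_j^2h_p^2/r_p^2).$$
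So it remains to bound $\sum_p\rho_j^2h_p^2/r_p^2$.

Points with $D_p<4r_p$ have $h_p\le10r_p$ by (6). They contribute $O(\sum_jW_j\rho_j^2)=O(\Lambda)$.

Now let $D_p\ge4r_p$ and $K=K(p)$. We claim that $W_j\ge|K|/13$. This is clear if $K\subseteq S_j$. Otherwise some $q\in K$ belongs to another cluster $S_{j'}$, and
$$\|c^*_j-c^*_{j'}\|\le2\|q-c_j^*\|\le2.5D_p.$$
Replace the center $c_j^*$ by $p$, and reassign points in two steps.

1. Move all of $S_j$ to $c^*_{j'}$. Since $c_j^*$ is the centroid of $S_j$, this costs $W_j\|c^*_j-c^*_{j'}\|^2\le6.25W_jD_p^2$.
2. Move all of $K$ to $p$. Each point of $K$ is at distance at least $3D_p/4$ from every old center and at most $D_p/4$ from $p$. So this saves at least $|K|D_p^2/2$.

The old solution was optimal, and the claim follows.

By the claim, Lemma 12 and (S2), these points satisfy $\rho_j^2/r_p^2=O(\Lambda/(k|K|r_K^2))=\tilde O(1)$. They contribute $\tilde O(\sum_ph_p^2)=\tilde O(\Lambda)$. ∎

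**Proof of Lemma 14.** Fix a seed that is good for $C^\circ$. We bound the three sums in (5).

*First sum.* The $c_j^*$ are centroids, so Lemma 12 gives
$$\sum_p\phi(p,j(p))\le\mathsf{OPT}-\Gamma+O(\gamma\Lambda).\tag{7}$$
By Lemmas 9 and 13, $\sum_p\Phi_m(p)$ exceeds the left side by $O(\gamma\Lambda)$ at most.

*Second sum.* For every $q\in K$, Lemma 9 with $j=j(q)$ and inequality (6) give
$$\Phi_0(K)=O(r_K^2+D_q^2+R_{j(q)}^2).$$
Average over $q\in K$ and use (S3). Each point lies in $O(L)$ cells, so the second sum is at most
$$O(\gamma)\sum_K\Big(\tau_Kr_K^2+\sum_{q\in K}(D_q^2+R_{j(q)}^2)\Big)=O(\gamma L\Lambda).$$

*Third sum.* Let $\lambda_p=\phi(p,j(p))-\min_j\phi(p,j)\ge0$. Since $\mathrm{cost}(Q,C^\circ)\ge\mathsf{OPT}$, inequality (7) gives $\sum_p\lambda_p=O(\gamma\Lambda)$. By Lemma 9, $\delta_\ell(p)\le\lambda_p+84\sigma_\ell e_p$.

Put $\delta'(p)=\min\{\delta_\ell(p),84\sigma_\ell e_p\}$ and $X_i=\sum_pw_p^{\ell,i}\delta'(p)$. Then $\mathbf EX_i\ge\mu_\ell-O(\gamma\Lambda)$. By (1) and Lemma 13, $\mathbf EX_i^2=\tilde O(\sigma_\ell^2\Lambda^2)$.

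The function $\ln(1+x)$ is increasing and is at least $x-x^2/2$ for $x\ge0$. Thus $M_\ell\ge\frac1{N_\ell}\sum_i(X_i-\theta_\ell X_i^2/2)$, and
$$\mathbf E(\mu_\ell-M_\ell)_+\le O(\gamma\Lambda)+\sqrt{\mathbf EX_1^2/N_\ell}+\theta_\ell\,\mathbf EX_1^2=\tilde O(\gamma\Lambda).$$

By Markov's inequality, with probability $0.99$ the average of $\sum_\ell(\mu_\ell-M_\ell)_+$ over the good seeds is $\tilde O(\gamma\Lambda)$. At least two thirds of the good seeds give at most three times this average. Hence $U\le\mathsf{OPT}-\Gamma+\tilde O(\gamma\Lambda)$ for at least $3/5$ of all seeds, which bounds the median. ∎

## B Missing Details in Section 4

**Proof of Lemma 15.** Call a level-$i$ cell *central* if it is within $g_i/d_0$ of one of $k$ fixed optimal centers of $\psi Q$. In each coordinate, independently, a given center is that close to a grid boundary with probability at most $3/d_0$. This bound allows for a shift with $O(L)$ bits per coordinate.

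Each center therefore yields at most $(1+3/d_0)^{d_0}\le e^3$ central cells per level in expectation. With probability $0.99$ there are $O(kL)$ central cells in total. The other cells of level $i$ together hold at most $4\mathsf{OPT}\,d_0^2/g_i^2=O(kL^2T_i)$ points. This proves (3).

By (3), only $O(kL^2)$ cells of level $i$ hold more than $T_i$ points, and the rest satisfy $\sum|K|^2=O(kL^2T_i^2)$. So Lemma 5(2) with $s=O(kL^2/\gamma^2)$ estimates all sizes within $\gamma T_i\le T_i/4$. Consequently:

- every nonempty cell of level $0$ is heavy, and no cell of the last level is heavy;
- a heavy cell of level $i$ has at least $T_i/4$ points, so there are $O(kL^3)$ heavy cells;
- a non-heavy cell of level $i$ with a heavy parent has at most $T_i$ points.

A heavy cell of level $i$ has $r_K^2=d_0o/(kT_i)$, which gives (S2). Its diameter is at most $r_K$, because $\psi$ does not contract $Q$. By (3) at level $i+1$, the cells of level $i$ own $O(kL^2T_i)$ points. These points contribute $O(L^3o)$ to $\sum_pr_p^2$. Summing over levels gives (S1).

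Suppose a heavy cell $K$ of level $i$ has $c_K$ heavy children, and put $\tau_K=2T_i(1+4c_K)$. The number $n_K$ equals $|K|$ minus the sizes of these children. Substituting the estimates causes an error of at most $\gamma\tau_K/2$. We add $\gamma\tau_K/2$ to the result to obtain $\hat n_K$.

Since $|K|\ge\max\{T_i/4,c_KT_i\}$, we have $\tau_K\le16|K|$. Also,
$$\sum_K\tau_Kr_K^2=\frac{2d_0o}k\sum_K(1+4c_K)=O(L^4o).$$
This gives (S3). ∎

**Proof of Lemma 16.** *Variance.* A point owned at level $i-1$ has $\mathbf Ew_p=1$ and $\mathbf Ew_p^2=kT_i=4d_0o/r_p^2$. The weights of two distinct points are independent unless both are owned at the same level $i-1$ and share a level-$i$ cell. In that case their covariance lies in $[0,k]$, and the cell has at most $T_i$ points. By Cauchy–Schwarz within each such cell, the variance in (1) is at most $8d_0o\sum_pg_p^2/r_p^2$.

*Reading a probe.* At level $i$, keep the updates of selected points in selected cells, as items $(\psi p,\Pi p)$. By (3) and Lemma 5(3), w.h.p. the selected cells satisfy $\sum\min\{1,|K|/T_i\}=O(L^2)$. Applying Lemma 5(3) to the point selection gives two further facts w.h.p.:

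- at most $\alpha=O(L^2)$ cells contain a kept point;
- every cell of size at most $T_i$ contains $O(L)$ kept points.

Hash the cells into $2\alpha$ buckets with a pairwise independent function, and run Lemma 5(1) with $s=O(L)$ in each bucket. Repeat this $O(L)$ times. W.h.p., each cell with a kept point is alone in its bucket in some repetition. So we recover all kept points in cells of size at most $T_i$.

These include every point that is owned at level $i-1$ and has $w_p\ne0$. From $\psi p$ we determine $K(p)$ and $w_p$. The space used is $\tilde O(t)$ bits.

*Anchors.* Every heavy cell contains a heavy cell $K$ without heavy children, possibly itself. Such a cell owns all its points. By (1) and (S2), $\sum_{p\in K}w_p$ has mean $|K|$ and variance $\tilde O(k)|K|^2$. By the second moment method, it is nonzero with probability $\tilde\Omega(1/k)$. Hence $\tilde O(k)$ probes hit every heavy cell w.h.p. ∎

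## C Missing Details in Section 5

**Proof of Lemma 17.** Clear denominators and replace each weighted point by copies. Round the copies to a grid of inverse-polynomial spacing. Make them distinct by giving each a serial number, in grid units, in an extra coordinate.

If every point moves by at most $\eta$, the square root of any cost changes by at most $\eta$ times the square root of the total weight. So for polynomial $n$ and $\Delta$, a successful run gives a solution of the weighted instance with cost at most $(1+\epsilon)\mathsf{OPT}+\epsilon/2$.

The value $\mathsf{OPT}$ is at most nine times the weight of the non-hub points. If hubs are heavy enough, each hub therefore has its own center within any prescribed inverse-polynomial distance. Moving these centers onto the hubs costs at most $\epsilon/2$.

For each site that has a center within $1/10$, keep its nearest center. The remaining centers are as numerous as the remaining sites, and Bob moves them onto those sites. Each removed center costs the light points at most its gain, which is at most $W/100$. Each newly covered site saves at least $W/100$. So the cost does not increase. ∎

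**Proof of Lemma 18.** For fixed $\zeta$, the variable $\langle\mathcal O^\top\zeta,z\rangle$ is subgaussian with variance proxy $T$. Once the random bits are fixed, Bob has at most $2^S$ possible outputs. The expected maximum over these outputs is at most $\sqrt{2TS\ln2}$, and it must be at least $T/5$. ∎

**Proof of Lemma 19.** *The instance is pinned.* The conditions on distances follow from the coordinates. A light point has $\|p\|^2=3+\|u_p\|^2$. By (4), its squared distance to its own hub is at most $\|p\|^2-0.9$.

If $p$ contributes to $\mathrm{gain}(c)$, it follows that $\|c\|\le4$ and $\langle p,c\rangle\ge0.45$. Since $\|u_p\|\le21/L$, one of $|\langle c,f_i\rangle|$ and $|\langle c,g_j\rangle|$ is at least $1/10$. Only $O(1)$ basis vectors can have this property, and only one component is near $c$. Thus $O(D)$ switches contribute, and $\mathrm{gain}(c)=O(D)\le W/100$.

*The maximum.* Fix a site and a sign vector $\chi$. For a set $S$ of light points of the site, let $w(S)$ be its weight and let $F(S)=\sum_{p\in S}w_pu_p$. Let $a_j(S)$ be its weight on side $\chi_j$ of switch $j$ minus its weight on the other side.

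Write the sum of positive parts in $G$ as a maximum over $S$. For fixed $S$, maximize the resulting quadratic over $\delta$, subject to the sign constraints. This shows that the required maximum is $\max_S\Psi(S)$, where
$$\Psi(S)=\sum_{p\in S}w_p\xi_p+\frac{P(S)}{W+w(S)},\qquad P(S)=2\sum_j(a_j(S))_+^2+\|F(S)\|^2 .$$

Call a point *active* if it is ballast or has $y\in I$. Each side of a switch has active weight $\theta\in[1,2]$. Let $S_\chi$ consist of the active points on side $\chi_j$ of every switch $j$. The two sides carry the same vectors $u_p$, so $P(S_\chi)$ and $w(S_\chi)$ do not depend on $\chi$. By (4),
$$\Psi(S_\chi)=G_0+\sigma\sum_j\chi_j(Y_{(i,j)}+b),\qquad G_0=\frac{P(S_\chi)}{W+D\theta}.$$

It remains to prove $\Psi(S)\le\Psi(S_\chi)$ for every $S$. Let $m_1$ and $m_2$ be the active and inactive weight of $S\triangle S_\chi$. Let $m_{1j}\le2\theta$ and $m_{2j}\le2$ be their parts in switch $j$.

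(a) Since $\sigma(B+1)\le1/(10W)$, equation (4) gives
$$\sum_Sw_p\xi_p-\sum_{S_\chi}w_p\xi_p\le\frac{0.1m_1-19m_2}W.$$

(b) We have $a_j(S)\le\theta-m_{1j}+m_{2j}$ and $(\theta-m_{1j})_+^2\le\theta^2-m_{1j}/2$. Hence
$$(a_j(S))_+^2\le\theta^2-m_{1j}/2+6m_{2j}.$$

(c) For each light point $p$ of the site, summing over its light points $q$ gives
$$\sum_qw_q|\langle u_p,u_q\rangle|\le2\sigma^2D^2+2D\Big(\sigma^2DL+\frac{400}{D^2L^2}\Big)\le\frac1{20}.$$
Writing $\|F(S)\|^2-\|F(S_\chi)\|^2=\langle F(S)-F(S_\chi),F(S)+F(S_\chi)\rangle$, we see that this difference is at most $0.1(m_1+m_2)$. We also get $P(S_\chi)\le9D$.

By (b) and (c), $P(S)\le P(S_\chi)-0.9m_1+12.1m_2$. The denominators in $\Psi(S)$ and $\Psi(S_\chi)$ lie in $[W,2W]$ and differ by at most $m_1+m_2$. Together with (a), this gives
$$W\big(\Psi(S)-\Psi(S_\chi)\big)\le(0.1m_1-19m_2)+(-0.45m_1+12.1m_2)+\frac{9D}W(m_1+m_2)\le0.\qquad∎$$

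**Proof of Proposition 20.** The hypothesis of Lemma 19 holds w.h.p. by Hoeffding's inequality.

*From centers to signs.* Fix a query, and consider a solution as in Lemma 17, with centers $f_i+\delta_i$ near the sites. Each light point is within $1.5$ of its own hub. It is at distance at least $1.9$ from all other hubs and from the centers of all other sites. Hence the cost equals $\mathrm{cost}_0-\sum G(\delta_i)$, where $\mathrm{cost}_0$ is the cost of serving all light points from their own hubs.

For arbitrary vectors $\delta_i$, the same expression is an upper bound on $\mathsf{OPT}$. Also $\mathsf{OPT}\le12M$.

Let $\chi_e$ be the sign of $\langle\delta_i,g_j\rangle$. Call $e$ *wrong* if $\chi_e(Y_e+b)<0$. Comparing with the best choice of signs in Lemma 19 gives
$$2\sigma\sum_{e\text{ wrong}}|Y_e+b|\le\epsilon\,\mathsf{OPT}+\epsilon\le13\epsilon M .$$

Alice sends the memories of $2L+1$ independent runs, and Bob redefines each $\chi_e$ by majority vote. W.h.p., at least $60\%$ of the runs succeed. In that case, whenever the majority is wrong on $e$, at least $10\%$ of all runs are successful and wrong on $e$. The exceptional events contribute at most $(1+B)2^{-\Omega(L)}\le\epsilon$ per switch. Therefore, for each query,
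$$\frac1M\,\mathbf E\sum_{e\text{ wrong}}|Y_e+b|\le\frac{80\epsilon}\sigma\le\frac{80}{L^9\sqrt N}.\tag{8}$$

*From signs to values.* Bob can try every query on the same message. For fixed $(\beta,x,t)$ he computes
$$\hat Y_e=\frac12\int_{-B}^B\chi_e(b)\,db.$$
If no sign is wrong, this is $Y_e$ truncated to $[-B,B]$. Let $\omega_e$ be the measure of the set of $b$ for which $e$ is wrong. Then
$$|\hat Y_e-Y_e|\le\omega_e+Y_e^2/B.$$

The integral of $|Y_e+b|$ over a set of measure $\omega_e$ is at least $\omega_e^2/4$. So by (8), the average of $\mathbf E\omega_e^2$ over the switches is at most $640/(L^7N)$. Since $\mathbf EY_e^2\le1/N$, the average of $\mathbf E|\hat Y_e-Y_e|$ is at most $2/(L^2\sqrt N)$.

*From values to information.* Let $z$ be the vector of all $T=MD^2N$ signs held by Alice. The numbers
$$Z_{e\beta x}=\frac1{\sqrt N}\sum_y(-1)^{\langle x,y\rangle}z_{ey}(\beta)=\sqrt N\sum_{t=0}^s(-1)^t\,Y_e(\beta,x,t)$$
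form an orthogonal transform of $z$. Substituting $\hat Y$ for $Y$, Bob estimates them with average expected error at most $2/L$.

We have $\mathbf EZ_{e\beta x}^2=1$ and $\mathbf EZ_{e\beta x}^4\le3$, so $\mathbf E|Z_{e\beta x}|\ge1/\sqrt3$ by Hölder's inequality. The signs $\zeta$ of Bob's estimates therefore satisfy
$$\mathbf E\langle\zeta,Z\rangle\ge(1/\sqrt3-4/L)\,T\ge T/5.$$
By Lemma 18, an algorithm with $S$ bits satisfies $(2L+1)S=\Omega(MD^2N)=\tilde\Omega(kD/\epsilon^2)$. ∎

**Proof of Proposition 21.** Use $M=\lfloor k/2\rfloor$ components, orthonormal vectors $g_1,\dots,g_m$, and $d'=\lfloor d/2\rfloor$ further coordinates. In each component Alice inserts the points $p_j=g_j+u_j$ of weight $1$, where $u_j=z_j/\sqrt{Ld'}$ and $z_j$ is uniform in $\{\pm1\}^{d'}$. On query $J\in[m]$, Bob inserts in each component a hub at the origin and a site at $g_J$ of weight $W=200$.

A random $m\times d'$ sign matrix with $m\le d'$ has operator norm $O(\sqrt{d'})$ with probability at least $1-2e^{-d'}$ [Ver18, Theorem 4.4.5]. So w.h.p. the Gram matrix of the $p_j$ has norm at most $2$ in every component. Then
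$$\mathrm{gain}(c)\le\max_{S\ne\emptyset}\frac{\|\sum_{j\in S}p_j\|^2}{|S|}\le2,$$
and the instance is pinned.

In a solution as in Lemma 17, the center $g_J+\delta$ serves exactly the site and $p_J$. Its cost exceeds the best possible by $201\|\delta-u_J/201\|^2$. Since $\mathsf{OPT}\le2mM$, the sum of $\|201\delta-u_J\|^2$ over all components is at most $603\,\epsilon mM$.

Each coordinate in which $\delta$ and $z_J$ differ in sign adds at least $1/(Ld')$ to this sum. Hence the fraction of such coordinates is at most $603\,\epsilon mL\le1/100$.

Trying every $J$, Bob obtains a guess $\zeta$ for all $T=Mmd'$ signs. Each query succeeds with probability at least $0.65$, so
$$\mathbf E\langle\zeta,z\rangle\ge(0.65\cdot0.98-0.35)\,T\ge T/5.$$
Lemma 18 completes the proof. ∎
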